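\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Riem}{Riem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ld}{(L_k)_{\rm dist}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\nrm}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Piecewise flat approximation of the Hirzebruch $L$-forms\\ and the $\eta$-invariant}
\author{Claude}
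\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cheeger showed in 1983 that the $\eta$-invariants of the links in a piecewise flat manifold are the coefficients of a cycle dual to the Hirzebruch class $L_k$. We study this cycle when the piecewise flat metric approximates a smooth Riemannian metric $g$ on a shape-regular triangulation of mesh size $h$. We prove that, in every dimension and degree, the cycle converges to the Chern--Weil form $L_k(g)$. The rate is $O(h)$ in the flat norm, and it is sharp. This is the counterpart, for the signature, of the Cheeger--M\"uller--Schrader theorem on Lipschitz--Killing curvatures. We also prove that the $\eta$-invariants of piecewise flat approximations of a $(4k-1)$-manifold converge to its Atiyah--Patodi--Singer $\eta$-invariant.
\end{abstract}

\section{Introduction}

The Hirzebruch form $L_k(g)$ of a Riemannian metric is a closed $4k$-form, polynomial of degree $2k$ in the curvature tensor. Its integral over a closed oriented $4k$-manifold is the signature. The classes of these forms determine the rational Pontryagin classes, and $3L_1(g)$ is the first Pontryagin form.

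Both the Gauss--Bonnet integrand and the $L$-forms have analogues for piecewise flat metrics, found by Cheeger~\cite{Ch}. The first is built from angles. It is one of the piecewise flat Lipschitz--Killing curvatures, as is Regge's scalar curvature~\cite{Re}. Cheeger, M\"uller and Schrader~\cite{CMS} proved that these curvatures converge as measures to their smooth counterparts under refinement. The analogue of $L_k$ is built from spectral invariants, and their theorem does not cover it. This leaves open the question that we answer here: does Cheeger's cycle approximate the \emph{form} $L_k(g)$, or does it only represent the same class?

Theorem~\ref{thm:conv} shows that it approximates the form. Let $g_h$ be the piecewise flat metric whose edge lengths are the $g$-distances between the vertices of a shape-regular triangulation. Then the cycle of $g_h$ has bounded mass, and its action on a test form $\varphi$ differs from $\int_M L_k(g)\wedge\varphi$ by at most $Ch\|d\varphi\|_{L^\infty}$. On a four-manifold, for example,
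\[
\sum_{\text{vertices } v\in U}\eta(\text{link of }v)=\frac13\int_U p_1(g)+O(h)
\]
for every smoothly bounded domain $U$. Theorem~\ref{thm:eta} gives the corresponding result for the $\eta$-invariant of the manifold itself. We know of no earlier convergence result for either quantity, even for $k=1$.

\paragraph{The $L$-forms of a piecewise flat metric.}
Let $M$ have dimension $N=4k+m$. The unit normal directions to an $m$-simplex $S$ form a piecewise spherical $(4k-1)$-sphere, the link of $S$. Let $\eta_S$ be its $\eta$-invariant. Cheeger's cycle is the current
\[
\pair{\Ld(g_h)}{\varphi}=\sum_S\eta_S\int_S\varphi .
\]
There are about $h^{-N}$ terms, so a bound on the mass calls for $\eta_S=O(h^{4k})$. The links are only $O(h^2)$-close to the round sphere, they are singular, and no closed formula for $\eta_S$ is available. This is the main difficulty.

\paragraph{Strategy of the proof.}
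We take our approach from Gawlik and Neunteufel's analysis of the distributional Einstein tensor~\cite{GN}, which builds on~\cite{Ga}. They join two metrics by a path of Regge metrics and write the error as the integral of a linearized curvature. They then estimate the linearization in a form in which the derivatives act on the test field. Our version of their formula is
\[
\frac{d}{dt}\pair{\Ld}{\varphi}=\sum_v\sum_S D\eta_S[\sigma_v]\int_{v*S}d\varphi ,
\]
where $\sigma_v$ is the part of the metric variation assigned to the vertex $v$. To bound the coefficients, we show that $\eta_S$ is a smooth function of the edge lengths that vanishes to order $2k$ at every flat configuration. The formula then compares a triangulation with its subdivisions, at a summable cost. Repeated subdivision leads to periodic triangulations, where invariant theory identifies the limit.

\paragraph{Related work.}
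Invariant theory is also the means of identifying the limit in~\cite{CMS}. Our vanishing result adapts the reflection argument behind Gilkey's theorem~\cite{Gi,ABP} to a nonlocal functional of measurable metrics. We use Hodge theory for such metrics as in Teleman~\cite{Te}, and finite propagation speed as in~\cite{CGT}. Other local representatives of the Pontryagin classes have been constructed combinatorially (see~\cite{GM} and the survey~\cite{Gai}) and analytically~\cite{CST,MW}. L\^e~\cite{Le} recovers Pontryagin forms from point clouds by applying the Chern--Weil polynomial to an estimated curvature tensor, which is a different construction from the one studied here.

\paragraph{Outline.}
Section~\ref{sec:evolution} describes how spectral asymmetry varies with the metric. Section~\ref{sec:dist} applies this to Cheeger's cycle. Section~\ref{sec:conv} proves convergence of the cycle, and Section~\ref{sec:eta} proves convergence of the $\eta$-invariant.

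\section{Evolution of spectral asymmetry}\label{sec:evolution}

Throughout, $k\ge1$ and $q=4k-1$. Let $Y$ be a closed oriented $q$-manifold with a smooth metric $\gamma_0$. Let $\mathcal M_c$ be the set of measurable metrics with $c^{-1}\gamma_0\le\gamma\le c\gamma_0$. The union $\mathcal M=\bigcup_c\mathcal M_c$ is open in the space of $L^\infty$ symmetric $(0,2)$-tensor fields. We call its elements \emph{bounded metrics}.

For $\gamma\in\mathcal M$, let $B_\gamma=*_\gamma d$ act on the $L^2$ forms of degree $2k-1$ whose distributional exterior derivative is in $L^2$. This construction is invariant under orientation-preserving bi-Lipschitz homeomorphisms~\cite{Te}. Reversing the orientation changes the sign of $B_\gamma$, and $B_{s^{-2}\gamma}=sB_\gamma$.

The operator $B_0=B_{\gamma_0}$ is self-adjoint, and its kernel consists of the closed forms. Let $\Pi$ be the orthogonal projection onto the orthogonal complement $\mathcal H$ of the kernel. By Weyl's law, $B_0^{-1}:\mathcal H\to\mathcal H$ lies in the Schatten class $\mathfrak S_r$ for every $r>q$. Define a positive endomorphism field $A$ by $*_\gamma=*_{\gamma_0}A$ on $(2k-1)$-forms. Then $(\alpha,\beta)_\gamma=(A\alpha,\beta)_{\gamma_0}$, and $B_\gamma=A^{-1}B_0$ is self-adjoint for this inner product. On $\mathcal H$, set
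\[
G=\Pi A^{-1},\qquad W=G^{-1/2},\qquad K=WB_0^{-1}W .
\]
The map $v\mapsto A^{-1}Wv$ is an isometry of $\mathcal H$ onto the $\gamma$-orthogonal complement of $\ker B_\gamma$. It intertwines $K$ with $B_\gamma^{-1}$. Hence the nonzero eigenvalues $\lambda_j$ of $B_\gamma$ are the reciprocals of the eigenvalues of $K$, and
\[
\eta_\gamma(z)=\sum_j\sgn(\lambda_j)|\lambda_j|^{-z}
\]
converges for $\operatorname{Re}z>q$. The \emph{$\eta$-invariant} $\eta(\gamma)$ is the value at $z=0$ of the meromorphic continuation, when this exists. For smooth metrics it is the invariant of~\cite{APS}.

\subsection{Evolution of the truncated $\eta$-invariant}

Fix a real even Schwartz function $\theta$ with $\int\theta=1$ whose Fourier transform is supported in $(-1,1)$. Define the odd functions
\[
f(\lambda)=\sgn\lambda-2\int_0^\lambda\theta,\qquad \zeta(\lambda)=\lambda\theta(\lambda).
\]
Both decay rapidly at infinity, with all their derivatives. For $s>0$ put $E_s(\gamma)=\sum_j f(s\lambda_j)$. Then
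\begin{equation}\label{scale}
E_s(\gamma)=E_1(s^{-2}\gamma),\qquad s\,\partial_sE_s(\gamma)=-2\Tr\zeta(sB_\gamma).
\end{equation}

\begin{proposition}\label{prop:Edot}
Fix $s>0$. The function $E_s$ is smooth on $\mathcal M$, and each of its derivatives is bounded on each $\mathcal M_c$. If $\gamma_i\to\gamma$ almost everywhere within some $\mathcal M_c$, then $E_s(\gamma_i)\to E_s(\gamma)$. Moreover,
\begin{equation}\label{Edot}
DE_s(\gamma)[\sigma]=2\Tr\big(A^{-1}\dot A\,\zeta(sB_\gamma)\big),
\end{equation}
where a dot denotes the derivative in the direction $\sigma$. The field $A^{-1}\dot A=*_\gamma^{-1}\dot *_\gamma$ depends only on the pointwise values of $\gamma$ and $\sigma$.
\end{proposition}

\begin{proof}
On $\mathcal M_c$ the spectrum of $G$ stays in a compact subset of $(0,\infty)$. So $W$ depends smoothly on $\gamma$ in operator norm, and $K$ depends smoothly on $\gamma$ in $\mathfrak S_{4k}$, with bounded derivatives.

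The function $F(\mu)=f(s/\mu)$ extends smoothly to $\mu=0$ and vanishes there to infinite order. On a bounded interval containing the spectra of all these $K$, write $F(\mu)=\mu^{4k}F_1(\mu)$ with $F_1\in C_c^\infty(\R)$. Then
\[
E_s(\gamma)=\Tr\big(K^{4k}F_1(K)\big),\qquad F_1(K)=\int\widehat{F_1}(t)e^{itK}\,dt .
\]
The map $K\mapsto K^{4k}$ is a continuous polynomial from $\mathfrak S_{4k}$ to the trace class. By Duhamel's formula, the $j$th derivative of $K\mapsto e^{itK}$ on self-adjoint operators has norm at most $|t|^j$. This proves smoothness and the bounds.

If $\gamma_i\to\gamma$ almost everywhere in $\mathcal M_c$, then $A_i^{-1}$, $G_i$ and $W_i$ converge strongly. Approximating $B_0^{-1}$ by operators of finite rank gives $K_i\to K$ in $\mathfrak S_{4k}$. Hence $E_s(\gamma_i)\to E_s(\gamma)$.

Finally, cyclicity of the trace gives $\dot E_s=\Tr(F'(K)\dot K)$. Let $Kv=\mu v$ with $\|v\|=1$, and let $\omega=A^{-1}Wv$. From $W\dot GW=-(\dot WW^{-1}+W^{-1}\dot W)$ and $\dot G=-\Pi A^{-1}\dot AA^{-1}$ we get
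\[
(\dot Kv,v)_{\gamma_0}=-\mu(\dot GWv,Wv)_{\gamma_0}=\mu(A^{-1}\dot A\omega,\omega)_\gamma .
\]
Since $\mu F'(\mu)=2\zeta(s/\mu)$, summing over an eigenbasis gives~\eqref{Edot}.
\end{proof}

The next proposition is the source of the cancellation in all our estimates.

\begin{proposition}\label{prop:vanish}
Let $Y=\mathbb S^q\subset\R^{4k}$. Suppose that the smooth metric $\gamma_0$ is invariant under the group $O(q)$ of orthogonal maps fixing a unit vector $e$. Then $D^jE_s(\gamma_0)=0$ for $0\le j<2k$.
\end{proposition}

\begin{proof}
Let $u$ be the coordinate on $\R^{4k}$. Consider first tensors of the form
\[
\sigma_i=(a_i\cdot u)^{n_i}(b_i\cdot du)^2\big|_{\mathbb S^q},\qquad i=1,\dots,j .
\]
The vectors $e,a_1,b_1,\dots,a_j,b_j$ number at most $4k-1$, so they lie in a hyperplane through the origin. Reflection in this hyperplane reverses the orientation of $\mathbb S^q$ and preserves $\gamma_0+\sum t_i\sigma_i$. The spectrum for this metric is therefore symmetric, and $E_s(\gamma_0+\sum t_i\sigma_i)=0$ for all small $t_i$. Thus $D^jE_s(\gamma_0)[\sigma_1,\dots,\sigma_j]=0$.

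By polarization, these tensors span the restrictions of all symmetric tensors with polynomial coefficients. So $D^jE_s(\gamma_0)$ vanishes on such restrictions. Any $\sigma\in L^\infty$ is the almost everywhere limit of a uniformly bounded sequence $\sigma^{(n)}$ of them, by mollification and the Weierstrass theorem. By Proposition~\ref{prop:Edot}, the functions $t\mapsto E_s(\gamma_0+t\sigma^{(n)})$ converge pointwise near $0$ to $E_s(\gamma_0+t\sigma)$, and their derivatives of each order are uniformly bounded. Their derivatives therefore converge too. Hence $D^jE_s(\gamma_0)[\sigma,\dots,\sigma]=0$, which suffices because $D^jE_s(\gamma_0)$ is symmetric.
\end{proof}

\subsection{Relation to the $\eta$-invariant}

We first record that traces such as~\eqref{Edot} are local at scale $s$.

\begin{lemma}\label{lem:local}
Suppose that an open set $U\subset(Y,\gamma)$ is identified with an open subset of $(Y',\gamma')$ by a locally bi-Lipschitz homeomorphism preserving metric and orientation. Let $\chi$ be a bounded endomorphism field. Suppose there is a Lipschitz function $\psi$ with compact support in $U$ such that $|d\psi|_\gamma\le1$ and $\psi\ge s$ on the support of $\chi$. Then $\Tr(\chi\zeta(sB_\gamma))=\Tr(\chi\zeta(sB_{\gamma'}))$.
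\end{lemma}

\begin{proof}
Let $\omega(t)=e^{itB_\gamma}\omega_0$. The commutator $[B_\gamma,\psi]=*_\gamma(d\psi\wedge\cdot)$ has pointwise norm at most $1$. Gr\"onwall's inequality gives
\[
\|e^{-a\psi}\omega(t)\|\le e^{a|t|}\|e^{-a\psi}\omega_0\|\qquad(a>0),
\]
first for $\omega_0$ in the domain and then by density. Suppose that $\omega_0$ vanishes outside the support of $\chi$, and let $a\to\infty$. We find that $\omega(t)$ is supported in the support of $\psi$ for $|t|<s$. It is then also a weak solution of $\partial_t\omega=iB_{\gamma'}\omega$, so it equals $e^{itB_{\gamma'}}\omega_0$. Since $\widehat\zeta$ is supported in $(-1,1)$, Fourier inversion shows that $\zeta(sB_\gamma)\chi$ and $\zeta(sB_{\gamma'})\chi$ are the same operator on forms over $U$, extended by zero.
\end{proof}

\begin{lemma}\label{lem:mellin}
If $E_s(\gamma)=a+O(s)$ as $s\to0$, then $\eta(\gamma)$ exists and equals $a$.
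\end{lemma}

\begin{proof}
For $\operatorname{Re}z>q$ we have
\[
\int_0^\infty s^{z-1}E_s(\gamma)\,ds=\eta_\gamma(z)\int_0^\infty s^{z-1}f(s)\,ds .
\]
Both $E_s(\gamma)$ and $f(s)$ decay rapidly as $s\to\infty$, and $f(s)=1+O(s)$ as $s\to0^+$. So the two integrals equal $a/z$ and $1/z$, up to functions holomorphic in $\operatorname{Re}z>-1$.
\end{proof}

We call a bounded metric \emph{polyhedral of type $(c,h)$} if two conditions hold. First, $Y$ is triangulated as a combinatorial manifold by simplices isometric to geodesic simplices, all of curvature $0$ or all of curvature $1$. Second, a homeomorphism preserving each simplex makes the metric $c$-bi-Lipschitz to the one in which all simplices are Euclidean and regular with edge length $h$.

\begin{lemma}\label{lem:poly}
There is $s_0=s_0(k,c)>0$ such that $\eta(\gamma)=E_s(\gamma)$ whenever $\gamma$ is polyhedral of type $(c,h)$ and $0<s\le s_0h$.
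\end{lemma}

\begin{proof}
The proof is given in Appendix~\ref{app}.
\end{proof}

In~\cite{Ch}, the operator of a polyhedral metric is defined on the complement of the codimension-2 skeleton. That skeleton can be cut off by functions whose differentials tend to zero in $L^2$. So the maximal domain of $d$ on the complement is our domain, and by duality the minimal one is too. The two definitions of $\eta$ thus agree.

\section{Distributional $L$-forms}\label{sec:dist}

Let $M$ be a closed oriented smooth manifold of dimension $N=4k+m$, with $m\ge0$. Let $\T$ be a smooth triangulation of $M$ in the sense of Whitehead. We reserve the letters $T$ and $S$ for simplices of dimensions $N$ and $m$. We identify a piecewise flat metric on $\T$ with its vector $x=(x_{vw})$ of squared edge lengths. These vectors form an open cone.

For $T\supset S$, the tangent cone of $T$ along $S$, modulo the directions of $S$, is a simplicial cone of dimension $4k$. It carries the quotient Euclidean norm $|\cdot|_x$. These cones and norms agree on common faces. The \emph{link} of $S$ is the set $\{|\xi|_x=1\}$ in their union. It is a piecewise spherical PL sphere of dimension $q$, oriented by the orientations of $M$ and $S$. Let $\eta_S(x)$ be its $\eta$-invariant. This number depends only on the edges of the simplices $T\supset S$, and it is unchanged when $x$ is rescaled.

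\begin{definition}
The \emph{distributional $L$-form} of $x$ is the current acting on smooth $m$-forms by
\[
\pair{\Ld(x)}{\varphi}=\sum_S\eta_S(x)\int_S\varphi .
\]
\end{definition}

We use the following result, and we fix the sign convention for links so that it holds as stated.

\begin{theorem}[Cheeger {\cite[Section 9]{Ch}}; see also \cite{Gai}]\label{thm:cheeger}
For every piecewise flat metric $x$, the chain $\sum_S\eta_S(x)S$ is a cycle. Its real homology class is Poincar\'e dual to $L_k(M)$.
\end{theorem}

The current does not change when $\T$ is linearly subdivided and the metric is kept. Indeed, a new $m$-simplex inside an old one has the same link. Any other new $m$-simplex has a normal cone that splits off a line. Its link then has an orientation-reversing isometry, so its coefficient is zero.

\subsection{The coefficients near a flat metric}

Call a vector $y$ of squared edge lengths \emph{flat at $S$} if the dihedral angles sum to $2\pi$ around every $(N-2)$-simplex containing $S$. In that case the link of $S$ is isometric to the round sphere. This follows by induction on the codimension of the simplices containing $S$: each link of dimension at least $2$ is a simply connected closed manifold of constant curvature $1$.

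\begin{proposition}\label{prop:coef}
The function $\eta_S$ is smooth. If $y$ is flat at $S$, then $D^j\eta_S(y)=0$ for $0\le j<2k$.
\end{proposition}

\begin{proof}
Fix any piecewise flat metric $y$. Identify its link with $\mathbb S^q$ by a bi-Lipschitz map, chosen to be an isometry if $y$ is flat at $S$. For $x$ near $y$, pull back the metric of the link of $x$ by $\xi\mapsto\xi/|\xi|_x$. This gives a bounded metric $\gamma(x)$ on $\mathbb S^q$. On each closed simplex of the link it is smooth jointly in $x$ and the point, so $x\mapsto\gamma(x)$ is smooth into $L^\infty$.

For $x$ near $y$, these metrics are polyhedral of a fixed type $(c,1)$. By Lemma~\ref{lem:poly}, $\eta_S(x)=E_s(\gamma(x))$ with $s$ independent of $x$. Now apply Propositions~\ref{prop:Edot} and~\ref{prop:vanish} and the chain rule.
\end{proof}

Consequently, if $y$ is flat at $S$ and $\epsilon z$ is small, Taylor's formula reads
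\begin{equation}\label{taylor}
\eta_S(y+\epsilon z)=\epsilon^{2k}\int_0^1\frac{(1-\tau)^{2k-1}}{(2k-1)!}\,D^{2k}\eta_S(y+\tau\epsilon z)[z,\dots,z]\,d\tau .
\end{equation}

\subsection{Evolution of the distributional $L$-forms}

If a vertex $v\notin S$ spans a simplex together with $S$, let $v*S$ denote that oriented simplex. Otherwise put $v*S=0$.

\begin{proposition}\label{prop:Ldot}
Let $x(t)$ be a smooth family of piecewise flat metrics. Write $\dot x=\sum_v\sigma_v$, where $\sigma_v$ vanishes on the edges not containing $v$. Then
\[
\frac{d}{dt}\pair{\Ld(x(t))}{\varphi}=\sum_v\sum_S D\eta_S(x)[\sigma_v]\int_{v*S}d\varphi .
\]
\end{proposition}

\begin{proof}
Let $Z_v=\sum_S D\eta_S(x)[\sigma_v]\,S$. Apply Theorem~\ref{thm:cheeger} to $x+\tau\sigma_v$ and differentiate at $\tau=0$. This shows that $Z_v$ is a null-homologous cycle. In particular its coefficients sum to zero if $m=0$. A simplex $S$ occurs in $Z_v$ only if some $T$ contains both $S$ and $v$. So $Z_v$ lies in the closed star of $v$, which is a cone, and $Z_v=\partial(v*Z_v)$. Stokes' theorem completes the proof.
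\end{proof}

\section{Convergence}\label{sec:conv}

Now let $g$ be a smooth metric on $M$. Let $\widehat T=\{1\ge u_1\ge\dots\ge u_N\ge0\}$. An ordering of the vertices of $\T$ gives a smooth parametrization $\Phi_T:\widehat T\to T$ of each $N$-simplex. We call $\T$ \emph{$C_0$-regular} if there are numbers $h_T>0$ such that
\begin{equation}\label{regular}
C_0^{-1}h_T|\xi|\le|d\Phi_T(\xi)|_g\le C_0h_T|\xi|,\qquad|\nabla d\Phi_T|_g\le C_0h_T^2 .
\end{equation}
This is the usual shape-regularity condition for curved elements. Reordering the vertices changes $C_0$ by at most a dimensional factor. We set $h=\max_Th_T$ and do not assume quasi-uniformity.

Condition~\eqref{regular} bounds the solid angles from below. Hence boundedly many simplices meet at a vertex, and simplices that meet have comparable $h_T$. Also $\vol(T)$ is comparable to $h_T^N$. We measure test forms with the mesh-dependent seminorm
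\[
\nrm{\varphi}_\T=\sum_Th_T^{N+1}\|d\varphi\|_{L^\infty(T)}\le Ch\|d\varphi\|_{L^\infty(M)} .
\]

\begin{theorem}\label{thm:conv}
Let $(M,g)$ be a closed oriented Riemannian manifold of dimension $N=4k+m$, and let $C_0,C_1>0$. There are $C,h_0>0$, depending only on these data, with the following property. Let $\T$ be $C_0$-regular with $h\le h_0$, and suppose that
\[
|x_{vw}-\dist_g(v,w)^2|\le C_1h_T^4
\]
for every edge $vw$ of every $T$. Then $x$ is a piecewise flat metric, $|\eta_S(x)|\le Ch_T^{4k}$ whenever $S\subset T$, and
\begin{equation}\label{conv}
\Big|\pair{\Ld(x)}{\varphi}-\int_ML_k(g)\wedge\varphi\Big|\le C\nrm{\varphi}_\T
\end{equation}
for every smooth $m$-form $\varphi$.
\end{theorem}

\begin{corollary}\label{cor:conv}
The currents in Theorem~\ref{thm:conv} have uniformly bounded mass, and they converge weakly as measures to $L_k(g)$ as $h\to0$. For every smoothly bounded domain $U\subset M$,
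\[
\Big|\sum_S\eta_S(x)\int_{S\cap U}\varphi-\int_UL_k(g)\wedge\varphi\Big|\le C_Uh\|\varphi\|_{C^1} .
\]
\end{corollary}

\begin{remark}[Sharpness]
On quasi-uniform meshes, the bound $Ch\|d\varphi\|_{L^\infty}$ cannot be improved for any $g$ with $L_k(g)\not\equiv0$. Choose a ball and a smooth form $\varphi_0$ such that $L_k(g)\wedge\varphi_0$ is at least the volume form on the ball. Transplant a fixed nonnegative bump function from the interior of $\widehat T$ to each $T$ in the ball, and let $\varphi$ be $\varphi_0$ times the sum of these bumps. Then $\pair{\Ld(x)}{\varphi}=0$ and $\|d\varphi\|_{L^\infty}\le C/h$, while $\int L_k(g)\wedge\varphi\ge C^{-1}$.
\end{remark}

Below, $C$ denotes constants with the dependence stated in the theorem, and $h$ is sufficiently small. We use the standard expansion of the distance in normal coordinates at a point $o$:
\begin{equation}\label{normal}
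\begin{split}
\dist_g(\exp_oa,\exp_ob)^2&=|a-b|^2+\rho_o(a,b),\\
\rho_o(a,b)&=-\tfrac13\Riem_o(a,b,a,b)+O\big((|a|+|b|)^5\big).
\end{split}
\end{equation}
The function $\rho_o$ is smooth near the origin, uniformly in $o$. In particular $D\rho_o=O((|a|+|b|)^3)$.

\subsection{Comparison of two approximations}

Call $x$ \emph{$C_1$-admissible} on $\T$ if there are points $p_v\in M$ such that
\[
\dist_g(p_v,v)\le C_1h_T^2,\qquad|x_{vw}-\dist_g(p_v,p_w)^2|\le C_1h_T^4
\]
for all vertices $v\ne w$ of each $T$. The freedom to move the vertices will be needed when we subdivide.

\begin{lemma}\label{lem:compare}
Let $\T$ be $C_0$-regular, and let $x^0,x^1$ be $C_1$-admissible. Then both are piecewise flat metrics, $|\eta_S(x^i)|\le Ch_T^{4k}$ for $S\subset T$, and
\[
|\pair{\Ld(x^1)-\Ld(x^0)}{\varphi}|\le C\nrm{\varphi}_\T .
\]
\end{lemma}

\begin{proof}
Write $x^i_{vw}=\dist_g(p_v^i,p_w^i)^2+r^i_{vw}$. Let $p_v(t)$, $0\le t\le1$, be the short geodesic from $p_v^0$ to $p_v^1$. Give each vertex its own parameter $t_v\in[0,1]$, and set
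\[
x_{vw}(\mathbf t)=\dist_g\big(p_v(t_v),p_w(t_w)\big)^2+r^0_{vw}+\tfrac12(t_v+t_w)(r^1_{vw}-r^0_{vw}).
\]
Fix $S\subset T$ and a vertex $o$ of $S$. For the vertices of the star of $S$, put $a_v=\exp_o^{-1}p_v(t_v)$. Then $|a_v|\le Ch_T$ and $|\partial_{t_v}a_v|\le Ch_T^2$. By~\eqref{normal}, on this star we have
\[
h_T^{-2}x(\mathbf t)=y(\mathbf t)+h_T^2z(\mathbf t),\qquad y_{vw}=h_T^{-2}|a_v-a_w|^2,
\]
where $y$, $z$ and their first derivatives in $\mathbf t$ are bounded by $C$.

We claim that $y(\mathbf t)$ is flat at $S$. For $T'\supset S$, the map $\exp_o^{-1}\circ\,\Phi_{T'}$ has second derivatives of size $O(h_T^2)$. Its differential therefore differs by $O(h_T^2)$ from that of the affine map with vertex values $a_v$. So the straight simplices spanned by the $a_v$ are uniformly nondegenerate and coherently oriented in $T_oM$. Their dihedral angles differ by $O(h_T)$ from those of the curved simplices measured with $g$. Around an $(N-2)$-simplex containing $S$, the straight angles sum to a multiple of $2\pi$, by coherence of the orientations. The curved angles sum to $2\pi$. For small $h$ the two sums must agree, which proves the claim.

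Only finitely many combinatorial types of stars occur. For each type, $y(\mathbf t)$ stays in a fixed compact set of nondegenerate vectors. Hence $x(\mathbf t)$ is nondegenerate. By Proposition~\ref{prop:coef}, the derivatives of $\eta_S$ up to order $2k+1$ are bounded near that compact set. Formula~\eqref{taylor} with $\epsilon=h_T^2$ holds for every $\mathbf t$, so we may differentiate it. This gives
\[
|\eta_S(x(\mathbf t))|+|\partial_{t_v}\eta_S(x(\mathbf t))|\le Ch_T^{4k}.
\]
Now apply Proposition~\ref{prop:Ldot} along $\mathbf t=(t,\dots,t)$, with $\sigma_v=\partial_{t_v}x$. We obtain the integral representation
\[
\pair{\Ld(x^1)-\Ld(x^0)}{\varphi}=\int_0^1\sum_v\sum_S\partial_{t_v}\eta_S(x(\mathbf t))\Big(\int_{v*S}d\varphi\Big)\,dt .
\]
A term with $v*S\subset T$ is at most $Ch_T^{4k}h_T^{m+1}\|d\varphi\|_{L^\infty(T)}$. Each $T$ accounts for boundedly many terms.
\end{proof}

Write $\mathcal L(\T)$ for the current $\Ld(x)$ with $x_{vw}=\dist_g(v,w)^2$.

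\begin{lemma}\label{lem:subdiv}
Let $\T'$ be a linear subdivision of $\T$. Suppose that both are $C_0$-regular and that $h_{T'}\ge C_0^{-1}h_T$ whenever $T'\subset T$. Then
\[
|\pair{\mathcal L(\T')-\mathcal L(\T)}{\varphi}|\le C\nrm{\varphi}_\T .
\]
\end{lemma}

\begin{proof}
We have $\nrm{\varphi}_{\T'}\le C\nrm{\varphi}_\T$. By invariance under subdivision and Lemma~\ref{lem:compare}, it suffices to show that the piecewise flat metric of $\T$ is $C$-admissible on $\T'$.

Let $T$ have vertices $v_0,\dots,v_N$, and let $v\in T$ be a vertex of $\T'$ with barycentric coordinates $\lambda_i$. Let $p_v$ be the center of mass~\cite{Ka}, that is, the minimizer of $\sum_i\lambda_i\dist_g(\cdot,v_i)^2$. It is unique, lies within $Ch_T$ of $v_0$, and does not depend on the choice of $T\ni v$.

Use normal coordinates at $v_0$, in which $v_i$ has coordinates $a_i$. By~\eqref{normal}, the critical point equation shows that $p_v$ has coordinates $\sum\lambda_ia_i+O(h_T^3)$. By~\eqref{regular}, $v$ has coordinates $\sum\lambda_ia_i+O(h_T^2)$. So $\dist_g(p_v,v)\le Ch_T^2$.

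Let $w\in T$ be another vertex of $\T'$, with barycentric coordinates $\mu_i$. The squared distance from $v$ to $w$ in the flat simplex is
\begin{align*}
-\sum_{i<j}(\lambda_i-\mu_i)(\lambda_j-\mu_j)\dist_g(v_i,v_j)^2
&=\Big|\sum_i(\lambda_i-\mu_i)a_i\Big|^2+O(h_T^4)\\
&=\dist_g(p_v,p_w)^2+O(h_T^4),
\end{align*}
where both steps use~\eqref{normal}.
\end{proof}

\subsection{The limit on periodic triangulations}

Let $\K$ be a linear triangulation of $\R^N$ invariant under a lattice $\Gamma$. Given an inner product $Q$ and an algebraic curvature tensor $R$ on $\R^N$, assign to the edge with endpoints $a,b$ the numbers
\[
y_{ab}=Q(a-b,a-b),\qquad z_{ab}=-\tfrac13R(a,b,a,b).
\]
Choose representatives $S$ of the $m$-simplices modulo $\Gamma$. Define a constant $4k$-form $P_\K(Q,R)$ by requiring, for all constant $m$-forms $\varphi$, that
\begin{equation}\label{P}
P_\K(Q,R)\wedge\varphi=\frac{du_1\wedge\dots\wedge du_N}{(2k)!\,\vol(\R^N/\Gamma)}\sum_SD^{2k}\eta_S(y)[z,\dots,z]\int_S\varphi .
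\end{equation}
It is continuous in $Q$, and it is a homogeneous polynomial of degree $2k$ in $R$.

\begin{lemma}\label{lem:periodic}
Let $g$ be a smooth metric and $\varphi$ a smooth $m$-form near a compact convex $N$-dimensional polytope $\Omega\subset\R^N$. Give the edges of $s\K$ their $g$-distances as lengths. As $s\to0$, the sum of $\eta_S\int_S\varphi$ over the $m$-simplices of $s\K$ whose stars lie in $\Omega$ tends to $\int_\Omega P_\K(g,\Riem)\wedge\varphi$.
\end{lemma}

\begin{proof}
Each such simplex is $u+sS$, with $u\in s\Gamma$ and $S$ a representative. We have $\exp_u^{-1}(u+sa)=sa+O(s^2)$. By~\eqref{normal}, the squared edge lengths of the star are $s^2(y_s+s^2z_s)$, where $y_s$ is flat at $S$ as in Lemma~\ref{lem:compare}. Uniformly in $u$, the vectors $y_s,z_s$ differ by $O(s)$ from the vectors $y,z$ defined by $(g(u),\Riem(u))$. By~\eqref{taylor}, the simplex contributes
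\[
\frac{s^N}{(2k)!}D^{2k}\eta_S(y)[z,\dots,z]\int_S\varphi(u)+O(s^{N+1}).
\]
The total is a Riemann sum for the stated integral.
\end{proof}

Every pair $(Q,R)$ occurs at a point of some metric. The lemma therefore shows that $P_\K$ depends neither on $\Gamma$ nor on the representatives.

Let $\K_0$ be the Freudenthal triangulation~\cite{Fr}, cut out by the hyperplanes $u_i\in\Z$ and $u_i-u_j\in\Z$. Its $N$-simplices are obtained from $\widehat T$ by permuting coordinates and translating by $\Z^N$, and $\frac12\K_0$ subdivides $\K_0$. Put $P=P_{\K_0}$.

\begin{lemma}\label{lem:natural}
The form $P(g,\Riem)$ is a polynomial in the Pontryagin forms of $g$, with coefficients depending only on $N$ and $k$.
\end{lemma}

\begin{proof}
Let $\Lambda\in GL_N(\mathbb Q)$. Both $\K_0$ and $\Lambda\K_0$ are invariant under $n\Z^N$ for some integer $n\ge1$. They have a common invariant subdivision, namely the barycentric subdivision of the complex of intersections of their simplices.

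Take any smooth metric $g$ on the torus $\R^N/\Z^N$. After scaling by $s=1/(nj)$ with $j$ large, all three complexes triangulate the torus. They are regular with $h_T=s$ and a constant independent of $j$. By Lemma~\ref{lem:subdiv}, $\mathcal L(s\K_0)-\mathcal L(s\Lambda\K_0)\to0$.

Apply Lemma~\ref{lem:periodic} to the unit cube. It omits $O(s^{1-N})$ simplices, and each of them contributes $O(s^N)$ by Lemma~\ref{lem:compare}. So $P_{\Lambda\K_0}(g,\Riem)=P(g,\Riem)$. As $g$ is arbitrary, $P_{\Lambda\K_0}=P$.

A change of variables in~\eqref{P} gives $\Lambda^*P_{\Lambda\K_0}(Q,R)=P(\Lambda^*Q,\Lambda^*R)$. This holds also when $\det\Lambda<0$, since then both $\eta_S$ and the volume form change sign. Hence
\[
\Lambda^*P(Q,R)=P(\Lambda^*Q,\Lambda^*R)
\]
for rational $\Lambda$, and by continuity for all $\Lambda\in GL_N(\R)$.

Gilkey's theorem, in the algebraic form proved in~\cite[Section 2]{ABP}, says that an $O(N)$-equivariant homogeneous polynomial map of degree $2k$ from algebraic curvature tensors to $4k$-forms is a polynomial in the Pontryagin forms. It applies to $P(Q,\cdot)$ with $Q$ Euclidean. Equivariance extends the conclusion to all $Q$.
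\end{proof}

\subsection{Completing the argument}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Lemma~\ref{lem:compare} gives the first two assertions. It also reduces~\eqref{conv} to the same estimate for $\mathcal L(\T)$.

Subdivide each $T$ by transporting $2^{-j}\K_0$ with $\Phi_T$. The cuts are the sets where a sum of consecutive barycentric coordinates lies in $2^{-j}\Z$, so they agree on common faces. We obtain nested triangulations $\T_j$ with $\T_0=\T$. They are regular with sizes $2^{-j}h_T$ and a constant depending only on $C_0$ and $N$. Moreover $\nrm{\varphi}_{\T_j}\le2^{-j}\nrm{\varphi}_\T$. Lemma~\ref{lem:subdiv} gives
\begin{equation}\label{tele}
|\pair{\mathcal L(\T_{j+1})-\mathcal L(\T_j)}{\varphi}|\le C2^{-j}\nrm{\varphi}_\T .
\end{equation}

Keep $\T$ fixed and let $j\to\infty$. There are $O(2^{j(N-1)})$ simplices $S$ of $\T_j$ whose stars do not lie in a single $T$. Each contributes $O(2^{-jN})$ by Lemma~\ref{lem:compare}. To the others we apply Lemma~\ref{lem:periodic} in the charts $\Phi_T$. If a chart reverses orientation, both the sum and the integral change sign. By Lemma~\ref{lem:natural}, the form $P(g,\Riem)$ does not depend on the chart. Thus $\pair{\mathcal L(\T_j)}{\varphi}\to\int_MP(g,\Riem)\wedge\varphi$, and summing~\eqref{tele} yields
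\begin{equation}\label{convP}
\Big|\pair{\mathcal L(\T)}{\varphi}-\int_MP(g,\Riem)\wedge\varphi\Big|\le C\nrm{\varphi}_\T .
\end{equation}

It remains to show that $P=L_k$. Every closed oriented Riemannian $N$-manifold has triangulations to which~\eqref{convP} applies, namely the fine subdivisions $\T_j$ of any smooth triangulation. For closed $\varphi$ the right side of~\eqref{convP} vanishes, so Theorem~\ref{thm:cheeger} gives $\int_M(P-L_k)\wedge\varphi=0$. Take
\[
M=\mathbb{CP}^{2i_1}\times\dots\times\mathbb{CP}^{2i_r}\times\R^m/\Z^m,\qquad i_1+\dots+i_r=k,
\]
and let $\varphi$ be the volume form of the torus factor. The matrix of Pontryagin numbers of these products of projective spaces is nonsingular~\cite[Section 16]{MS}. So all coefficients of $P-L_k$ vanish.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conv}]
The mass of $\Ld(x)$ in $T$ is at most $Ch_T^{4k}h_T^m\le C\vol(T)$. Together with~\eqref{conv}, this gives the first statement. For the second, choose a smooth function $\chi:M\to[0,1]$ with $|d\chi|\le C_U/h$ that equals the indicator of $U$ outside the $h$-neighborhood of $\partial U$. The simplices meeting this neighborhood have total volume at most $C_Uh$. So replacing the indicator by $\chi$ changes both terms by at most $C_Uh\|\varphi\|_{L^\infty}$, and $\nrm{\chi\varphi}_\T\le C_Uh\|\varphi\|_{C^1}$.
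\end{proof}

\section{Convergence of the $\eta$-invariant}\label{sec:eta}

Since $E_s$ is defined for all bounded metrics, we can treat the $\eta$-invariant along the straight path $\widetilde g(t)=(1-t)g+tg_h$ used in~\cite{GN}.

\begin{theorem}\label{thm:eta}
Let $(M,g)$ be a closed oriented Riemannian manifold of dimension $q=4k-1$, and let $C_0\ge1$. There are $C,h_0>0$ with the following property. If $g_h$ is a polyhedral metric of type $(C_0,h)$ on $M$, and both $h$ and $\|g_h-g\|_{L^\infty}$ are at most $h_0$, then
\[
|\eta(g_h)-\eta(g)|\le Ch^{1-4k}\big(\|g_h-g\|_{L^\infty}+h^2\big)^{2k}.
\]
In particular, the error is $O(h)$ when $\|g_h-g\|_{L^\infty}=O(h^2)$.
\end{theorem}

The last condition holds for the piecewise flat metric with geodesic edge lengths on a quasi-uniform, shape-regular triangulation whose simplices are parametrized by centers of mass~\cite{DVW}.

\begin{proof}
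Fix a smooth $O(q)$-invariant metric $\gamma_0$ on $\mathbb S^q$ in which the ball $\mathbb B$ of radius $4$ about the pole $e$ is Euclidean. For $o\in M$ and small $s$, oriented normal coordinates dilated by $1/s$ identify the ball $B(o,4s)$ with $\mathbb B$. Given a bounded metric $\gamma$ close to $g$, let $\gamma^o$ equal $s^{-2}\gamma$ on $\mathbb B$ and $\gamma_0$ elsewhere. Then
\[
\|\gamma^o-\gamma_0\|_{L^\infty}\le C(\|\gamma-g\|_{L^\infty}+s^2).
\]
If $\sigma$ is supported in $B(o,s)$, then~\eqref{Edot} and Lemma~\ref{lem:local} give
\begin{equation}\label{transplant}
DE_s(\gamma)[\sigma]=DE_1(\gamma^o)[s^{-2}\sigma].
\end{equation}
By Propositions~\ref{prop:Edot} and~\ref{prop:vanish}, $\|DE_1(\gamma^o)\|\le C\|\gamma^o-\gamma_0\|_{L^\infty}^{2k-1}$. Cutting an arbitrary $\sigma$ into $O(s^{-q})$ pieces supported in such balls, we obtain
\begin{equation}\label{DEbound}
|DE_s(\gamma)[\sigma]|\le Cs^{-q}\big(\|\gamma-g\|_{L^\infty}+s^2\big)^{2k-1}\|\sigma\|_{L^\infty}.
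\end{equation}

Next we compare $E_s(g)$ with $\eta(g)$. Let $\chi$ be a smooth radial function of integral $1$ supported in the unit ball of $\R^q$. Let $\chi_o$ be the corresponding function on $B(o,s)$. The expansion of the volume form in normal coordinates gives
\[
s^{-q}\int_M\chi_o\,d\!\vol(o)=1-r,\qquad\|r\|_{L^\infty}\le Cs^2 .
\]
By~\eqref{DEbound}, $|DE_s(g)[rg]|\le Cs$. By~\eqref{transplant},
\[
DE_s(g)[\chi_og]=\frac{d}{dt}\Big|_{t=0}E_1\big((1+t\chi)g^o\big).
\]
For each small $t$, the metric $(1+t\chi)\gamma_0$ is smooth and $O(q)$-invariant. By Proposition~\ref{prop:vanish}, the function $\tau\mapsto E_1((1+t\chi)(\gamma_0+\tau))$ vanishes to order $2k$ at $\tau=0$. Hence so does its derivative in $t$. Taking $\tau=g^o-\gamma_0$ gives $|DE_s(g)[\chi_og]|\le Cs^{4k}$.

Integrating over $o$ and adding the term with $r$, we find $|DE_s(g)[g]|\le Cs$. By~\eqref{scale}, $s\,\partial_sE_s(g)=-2DE_s(g)[g]$, so $\partial_sE_s(g)$ is bounded for small $s$. Lemma~\ref{lem:mellin} now gives $|E_s(g)-\eta(g)|\le Cs$.

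Finally, take $s=s_0h$. By Lemma~\ref{lem:poly},
\[
\eta(g_h)-\eta(g)=\int_0^1DE_s(\widetilde g(t))[g_h-g]\,dt+\big(E_s(g)-\eta(g)\big).
\]
The integral is bounded by~\eqref{DEbound}. The last term is at most $Ch=Ch^{1-4k}(h^2)^{2k}$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:poly}}\label{app}

The absence of local contributions to the $\eta$-invariant of a polyhedral metric goes back to Cheeger~\cite{Ch}. We need it in an exact and uniform form, so we give a proof.

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
By~\eqref{scale} and Lemma~\ref{lem:mellin}, it suffices to show that $\Tr\zeta(sB_\gamma)=0$ for $s\le s_0h$.

\emph{A partition of unity.} Choose $\rho=\rho_0(k,c)h$ so that the balls of radius $3\rho$ about the vertices are disjoint and lie in the open stars of their centers. Let $\chi_v$ be a continuous function of the distance to $v$, equal to $1$ up to distance $\rho$ and to $0$ beyond $2\rho$. Put $\chi_0=1-\sum_v\chi_v$.

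Let $\lambda_v$ be the barycentric coordinates of the regular simplices. On the support of $\chi_0$, at least two of them are at least $2\delta$, for some $\delta=\delta(k,c)>0$. For an edge $e=vw$, set
\[
b_e=(\min(\lambda_v,\lambda_w)-\delta)_+,\qquad\chi_e=\chi_0\,b_e\Big/\sum_{e'}b_{e'},
\]
with $\chi_e=0$ where $\chi_0=0$. Then $\sum\chi_v+\sum\chi_e=1$. For small $s_0(k,c)$ and $s\le s_0h$, Lemma~\ref{lem:local} applies to $\chi_e$ on the open star of $e$, and to $\chi_v$ on the ball of radius $3\rho$. We compute each trace on a closed model space, whose operator we denote by $B$.

\emph{Edges.} Let $Z$ be the link of $e$. In the spherical case, the open star of $e$ is an open subset of the spherical join $\mathbb S^1*Z$. In the Euclidean case, it is a bounded open subset of $\R\times\operatorname{Cone}(Z)$. It then lies in the product of a long circle with the double of a large truncated cone over $Z$.

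In both models $O(2)$ acts isometrically through the circle. Reflections reverse the orientation, and $O(2)$ has the same orbits as $SO(2)$. Averaging $\chi_e$ over $SO(2)$ does not change $\Tr(\chi_e\zeta(sB))$. The average is invariant under reflections, and these anticommute with $\zeta(sB)$. So the trace is zero.

\emph{Vertices.} Put $p=2k-1$. The link $Z$ of $v$ is a PL sphere of dimension $2p$. The ball about $v$ has metric $dr^2+w(r)^2\gamma_Z$, where $w(r)=r$ or $\sin r$. Extend $w$ smoothly to an interval $[0,\ell]$, positive in the interior and equal to $\ell-r$ near $\ell$. This gives a bounded metric on the suspension of $Z$, which is our model.

Since $H^p(Z;\R)=0$, the $L^2$ forms of degree $p$ on $Z$ split orthogonally into exact and coexact forms, and $*_Z$ interchanges the two summands~\cite{Te}. Let $V$ be $-1$ on exact forms and $+1$ on coexact forms. Then
\[
d_ZV=d_Z,\qquad Vd_Z=-d_Z,\qquad *_ZV=-V*_Z .
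\]
On $p$-forms of the model, define
\[
\mathcal U(\alpha+dr\wedge\beta)=V\alpha-dr\wedge\beta .
\]
This is a unitary involution that commutes with $\chi_v$.

Let $\omega=\alpha+dr\wedge\beta$ lie in the domain of $B$. Write $d\omega=a+dr\wedge b$, so that $a=d_Z\alpha$ and $b=\partial_r\alpha-d_Z\beta$. The identities above give
\[
d(\mathcal U\omega)=a+dr\wedge Vb
\]
away from the two poles. To justify this, mollify $\omega$ in $r$, so that each term is separately in $L^2$, and pass to the limit. The identity extends across the poles, since in dimension $q\ge3$ a point can be cut off by functions whose differentials tend to zero in $L^2$. So $\mathcal U$ preserves the domain of $B$.

Finally, $B\omega=*_Zb\pm w^{-2}dr\wedge *_Za$ with a fixed sign. Therefore
\[
B\mathcal U\omega=*_ZVb\pm w^{-2}dr\wedge *_Za=-\mathcal UB\omega .
\]
Since $\zeta$ is odd, conjugation by $\mathcal U$ changes the sign of $\chi_v\zeta(sB)$. Its trace is thus zero as well.
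\end{proof}

\end{document}
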